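# The exact threshold for stable and low-degree computation of the scan statistic in a high-dimensional matrix

Claude

*Autonomous unpublished manuscript*

**Abstract.** We observe an $M\times N$ matrix of independent noise variables and look for an $m\times n$ submatrix with a large sum. The largest sum is the scan statistic, on which sharp submatrix detection rests. We determine the fraction of it that can be reached by procedures which are stable under small perturbations of the data. The fraction is an explicit function $\kappa$ of the shape of the submatrix. In the square case $\kappa=2\sqrt2/3$, which is the constant $4/3$ in the normalization of Gamarnik and Li.

A greedy procedure attains $\kappa$. Above $\kappa$, all stable procedures fail, and so do polynomials whose degree is of smaller order than the logarithm of the number of submatrices. The constant $4/3$ was known to be optimal for online procedures. Our proof uses one path of perturbed matrices and an uncrossing argument for an almost submodular function.

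## 1. Introduction

Sharp tests for a sparse submatrix, in Butucea and Ingster [7] and in Butucea and Gayraud [6], maximize a sum over all submatrices of a given size. Both papers note that this is infeasible, and they turn to a heuristic search. We ask how close to the maximum a feasible search can come.

Let $x_{ij}$, $i\in I=\{1,\dots,M\}$, $j\in J=\{1,\dots,N\}$, be i.i.d. observations. Let $X_{ij}$ be a real function of $x_{ij}$, the same for all $(i,j)$, such that
$$
\mathbb E X_{ij}=0,\qquad \mathbb E X_{ij}^2=1,\qquad \mathbb E e^{c_0|X_{ij}|}\le C_0 . \tag{1.1}
$$
The law may change with the dimensions, but $c_0$ and $C_0$ are fixed. This covers Gaussian entries and random signs. It also covers the weighted $\chi^2$ statistics of [6] under the null hypothesis, namely $X_{ij}=\sum_k w_k(z_{ij,k}^2-1)$ with independent standard Gaussian $z_{ij,k}$ and $\sum_k w_k^2=1/2$.

Put
$$
p=\frac mM,\qquad q=\frac nN,\qquad S=m\log(p^{-1})+n\log(q^{-1}),\qquad b=\frac{m\log(p^{-1})}{S}.
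$$
By transposition we may assume $b\le1/2$. All limits are taken under
$$
m,n\to\infty,\qquad p,q\to0,\qquad S=o(mn),\qquad 0<b_0\le b\le 1/2, \tag{1.2}
$$
with $b_0$ fixed. The last condition is the balance condition of [6, 7]. When $b\to0$, arbitrary rows followed by the best columns are asymptotically optimal, so there is no gap to study.

A *set of lines* is a subset $U$ of the disjoint union of $I$ and $J$. It has rows $A_U$, columns $B_U$ and entries $A_U\times B_U$. Its *weight*, *area* and *value* are
$$
|U|=b\,\frac{\#A_U}{m}+(1-b)\frac{\#B_U}{n},\qquad a(U)=\frac{\#A_U\,\#B_U}{mn},\qquad h(U)=\frac1{\sqrt{2mnS}}\sum_{(i,j)\in A_U\times B_U}X_{ij}.
$$
A *submatrix* $\xi$ is a set of $m$ rows and $n$ columns, so that $|\xi|=a(\xi)=1$. The distance between two submatrices is $d(\xi,\xi')=|\xi'\setminus\xi|=|\xi\setminus\xi'|$. The scan statistic is
$$
t^{scan}=\sqrt{2S}\,\max_\xi h(\xi).
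$$

A *procedure* $\hat\xi$ is a measurable function of $x$ and of an independent random seed, whose values are submatrices. Let $x^\varepsilon$ be obtained from $x$ by resampling each observation independently with probability $\varepsilon$. Let $\hat\xi^\varepsilon$ be the output on $x^\varepsilon$ with the same seed, and let $h^\varepsilon$ be the value computed from $x^\varepsilon$. We call the procedure *stable* if
$$
d(\hat\xi,\hat\xi^\varepsilon)\to0\ \text{ in probability, for some } \varepsilon\in(0,1] \text{ with } \varepsilon S\to\infty .
$$
This is a weak requirement. It puts no bound on the running time, and $\varepsilon$ may tend to $0$ almost as fast as $1/S$.

The aim of this paper is to show that the largest value accessible to stable procedures is
$$
\kappa=\frac{3-2b}{3\sqrt{1-b}}<1 . \tag{1.3}
$$

**Remark 1.1.** When $x_{ij}=X_{ij}$ is standard Gaussian, we may use instead the perturbation $x^\varepsilon=(1-\varepsilon)x+\sqrt{1-(1-\varepsilon)^2}\,\tilde x$, where $\tilde x$ is an independent copy of $x$. Theorems 3.1 and 4.1 and Corollary 4.1 then hold without the condition $S=o(mn)$. So does Corollary 4.2, with the ordinary degree of polynomials. The proofs indicate the changes.

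Section 2 describes earlier work. Section 3 gives a procedure that attains $\kappa$. Section 4 shows that $\kappa$ is optimal and applies this to polynomials and circuits. The proofs are in Section 5 and the Appendix.

## 2. Scan statistics and large average submatrices

For Gaussian entries, $\max_\xi h(\xi)\to1$ in probability; see [2, 18] for much finer results in the square case. Here is a short argument in our generality.

The upper bound is a union bound. For the lower bound, suppose that two submatrices share a fraction $u$ of their rows and a fraction $v$ of their columns. Their standardized sums have covariance $uv\le bu+(1-b)v$. The right-hand side is the covariance of
$$
\sqrt{b/m}\sum_{i\in A_\xi}z_i+\sqrt{(1-b)/n}\sum_{j\in B_\xi}z_j',
$$
where $z_i,z'_j$ are independent standard Gaussian variables. The expected maximum of this process is $(1+o(1))\sqrt{2S}$. Slepian's inequality and Gaussian concentration finish the argument.

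The heuristic recommended in [6, 7] is the alternating search of Shabalin et al. [17]. Gamarnik and Li [10] studied the square Gaussian case. Their constants are $\sqrt2$ times ours.

- The alternating search stops at the value $1/\sqrt2\approx0.707$.
- An incremental greedy procedure reaches $2\sqrt2/3\approx0.943$.
- Pairs of submatrices exhibit an overlap gap above $5/(3\sqrt3)\approx0.962$. They conjectured that this marks the onset of hardness.

An overlap gap is the usual way to rule out stable procedures and low-degree polynomials; see Gamarnik, Jagannath and Wein [9] and Wein [19]. Here it leaves open the interval between $0.943$ and $0.962$.

Bhamidi, Gamarnik and Gong [3] closed this interval for *online* procedures, which see the matrix progressively and commit to lines as they go. They used the branching overlap gap property of Huang and Sellke [11]. That method needs a whole tree of solutions with prescribed overlaps. An online procedure supplies such a tree, and so does a procedure whose overlaps concentrate, as in [11]. A procedure that is only stable supplies a path of solutions. To our knowledge, the threshold for stable procedures and for low-degree polynomials has remained open.

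We show that a path is enough. Somewhere on a long path of solutions there is a submatrix that can be taken apart in thin layers, with no group of outer layers more unusual than its entropy allows. The value of such a submatrix is at most $\int_0^1\sqrt{F'}=\kappa$, where $F(s)$ is the largest area of a part of weight $s$. This integral has the same form as the threshold of Addario-Berry and Maillard [1] for the continuous random energy model.

Three ingredients come from elsewhere. The lower bound on the probability of a long stable path follows Huang and Sellke [12]. The uncrossing is modelled on the monotonicity theorem for graph searching of Bienstock and Seymour [4]. The averaging over partitions of increasing size is borrowed from proofs of regularity lemmas.

Our results concern the null hypothesis and are unconditional. They do not cover all polynomial-time procedures, since that would imply $\mathrm P\ne\mathrm{NP}$. The different problem of testing for a planted submatrix is treated by Ma and Wu [15] under the planted clique hypothesis. Its statistical rates for general shapes are given by Knight and Chhor [13].

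## 3. A greedy procedure and its asymptotic behaviour

The following procedure is a version of the greedy procedure of [10], with finitely many rounds and smoothed choices. Fix an integer $r\ge1$, and put $\ell=\log(1/(pq))$ and $\varrho=b/(1-b)\le1$.

Form $m$ disjoint groups of $\lfloor 1/p\rfloor$ rows and $n$ disjoint groups of $\lfloor1/q\rfloor$ columns. Attach an independent standard Gumbel variable $G$ to each line. To *treat* a group of rows, let $B$ be the set of columns selected so far, and select the row of the group that maximizes
$$
\ell\,Y_i+G_i,\qquad Y_i=n^{-1/2}\sum_{j\in B}X_{ij}.
$$
Groups of columns are treated symmetrically, with $m^{-1/2}$ in place of $n^{-1/2}$.

In round $k=1,\dots,r$, treat new groups of rows until $\lfloor km/r\rfloor$ rows are selected. Then treat new groups of columns until $\lfloor k\varrho n/r\rfloor$ columns are selected. After round $r$, treat the remaining groups of columns. Call the output $\hat\xi_r$. It is computed in $O(MN)$ operations.

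**Theorem 3.1.** *Assume (1.1) and (1.2).*

1. *We have $\mathbb P\big(h(\hat\xi_r)\ge\kappa-1/r\big)\to1$.*
2. *Let $C_r=10\cdot4^r$ and suppose that $\min(m,n)\ge\ell^{C_r}$. For $\varepsilon=\ell^{-C_r}$ we have $\mathbb E\,d(\hat\xi_r,\hat\xi_r^\varepsilon)\to0$ and $\varepsilon S\to\infty$. Hence $\hat\xi_r$ is stable.*

## 4. Optimality of the boundary

The main result applies to every procedure, whatever its cost. It says that a procedure which exceeds $\kappa$ must change macroscopically as soon as $\varepsilon$ is much larger than $1/S$.

**Theorem 4.1.** *Assume (1.1) and (1.2). Fix $\gamma\in(0,1]$ and put $\delta=\gamma^2/512$. There is a constant $c=c(\gamma)>0$ such that, for all large enough dimensions, every procedure $\hat\xi$ and every $\varepsilon\in[1/S,1]$ satisfy*
$$
\mathbb P\Big(h(\hat\xi)\ge\kappa+\gamma,\quad h^\varepsilon(\hat\xi^\varepsilon)\ge\kappa+\gamma,\quad d(\hat\xi,\hat\xi^\varepsilon)\le\delta\Big)\le e^{-c\,\varepsilon S}. \tag{4.1}
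$$

### 4.1. Optimal boundary for stable procedures

Let $\mathcal S$ be an event, determined by $x$ and the seed, on which $h(\hat\xi)\ge\kappa+\gamma$. Let $\mathcal S^\varepsilon$ be the same event for $x^\varepsilon$. The perturbation operator is positive semidefinite and fixes constants. Together with Jensen's inequality for the seed, this gives $\mathbb P(\mathcal S\cap\mathcal S^\varepsilon)\ge\mathbb P(\mathcal S)^2$. Therefore
$$
\mathbb P(\mathcal S)^2\le e^{-c\,\varepsilon S}+\mathbb P\big(\mathcal S\cap\mathcal S^\varepsilon\cap\{d(\hat\xi,\hat\xi^\varepsilon)>\delta\}\big). \tag{4.2}
$$
Combining (4.2) with Theorem 3.1 gives the boundary.

**Corollary 4.1.** *Assume (1.1) and (1.2), and fix $\gamma>0$. Every stable procedure satisfies $\mathbb P(h(\hat\xi)\ge\kappa+\gamma)\to0$. If moreover*
$$
\min(m,n)/\ell^{C}\to\infty\quad\text{for every fixed }C, \tag{4.3}
$$
*then some stable polynomial-time procedure satisfies $\mathbb P(h(\hat\xi)\ge\kappa-\gamma)\to1$.*

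Condition (4.3) holds, for example, when $m$ and $n$ are at least a fixed positive power of $MN$.

### 4.2. Low-degree procedures and circuits

Equip $\mathbb R^M\times\mathbb R^N$ with the norm
$$
\|(y,y')\|^2=b\,\|y\|_2^2/m+(1-b)\|y'\|_2^2/n .
$$
The indicator vectors of submatrices satisfy $\|1_\xi\|=1$ and $\|1_\xi-1_{\xi'}\|^2=2d(\xi,\xi')$.

A map $f$ with values in this space has *degree at most $D$* if, for each value of the seed, each coordinate is a sum of square-integrable functions of at most $D$ observations. This is the coordinate degree of [14], and it includes all polynomials of degree $D$ with square-integrable terms. As in [9, 19], the output of $f$ must be close to an actual solution.

**Corollary 4.2.** *Assume (1.1) and (1.2), and fix $\gamma\in(0,1]$.*

1. *Let $f$ have degree at most $D$ and $\mathbb E\|f\|^2\le Q$, where $D,Q\ge1$ and $DQ=o(S)$. With probability tending to $1$, no submatrix $\xi$ satisfies both $h(\xi)\ge\kappa+\gamma$ and $\|f-1_\xi\|\le\gamma/100$.*
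2. *Under (4.3), there are a constant $C$, a map $f$ of degree at most $\ell^C$ with $\mathbb E\|f\|^2\le1$, and a procedure $\hat\xi$, such that $\mathbb E\|f-1_{\hat\xi}\|^2\to0$ and $\mathbb P(h(\hat\xi)\ge\kappa-\gamma)\to1$.*

Thus a polylogarithmic degree reaches $\kappa$, and no degree $o(S)$ does better. For comparison, exhaustive search examines $e^{(1+o(1))S}$ submatrices.

**Corollary 4.3.** *Assume (1.2), and let $x_{ij}=X_{ij}$ be random signs. Consider a Boolean circuit with unbounded fan-in, size $s\ge2$ and depth $k$, which outputs the binary indices of $m$ rows and $n$ columns. There is an absolute constant $C$ with the following property. If $(C\log s)^{k-1}\log(MN)=o(S)$, then for every fixed $\gamma>0$ the probability that the output is a submatrix of value at least $\kappa+\gamma$ tends to $0$.*

## 5. Proofs

By (1.1) and $S=o(mn)$, we have
$$
\log\mathbb Ee^{\lambda X_{ij}}=(1+o(1))\lambda^2/2\quad\text{uniformly for }|\lambda|\le C\sqrt{S/(mn)}, \tag{5.1}
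$$
for every fixed $C$. For Gaussian entries this is an identity for all $\lambda$. The condition $S=o(mn)$ is used only in such expansions of moment generating functions.

### 5.1. Proof of Theorem 3.1

Neither run of the procedure, on $x$ or on $x^\varepsilon$, has looked at the entries of a group before that group is treated. These entries are therefore independent of all earlier selections in both runs.

**Value.** Treat a group of rows when $vn$ columns have been selected. Either $v=0$ or $v$ is bounded away from $0$. By (5.1) and the Gärtner–Ellis theorem [8, Theorem 2.3.6], for fixed $y>0$,
$$
\mathbb P\Big(Y_i>y\sqrt{2v\log(p^{-1})}\Big)=p^{\,y^2+o(1)}\qquad(v>0).
$$
Hence $\max_iY_i\ge(1-o(1))\sqrt{2v\log(p^{-1})}$ with probability tending to $1$.

The selected row has $Y\ge\max_iY_i-(\max_iG_i-\min_iG_i)/\ell$, and the last term has bounded expectation. Also, $\max_iY_i\ge Y_1$ and $\mathbb EY_1^2\le1$. So the expected shortfall of the selected $Y$ below $\sqrt{2v\log(p^{-1})}$ is $o(\sqrt{\log(p^{-1})})$. The same holds for columns.

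Each entry of $\hat\xi_r$ is counted once, when the later of its two lines is selected. Up to these shortfalls, a row adds $\sqrt{bv}/m$ to the value. A column selected after $um$ rows adds $\sqrt{(1-b)u}/n$. By Markov's inequality, $h(\hat\xi_r)$ is at least
$$
\frac1r\sum_{k=1}^r\left(\sqrt{b\varrho\,\frac{k-1}r}+\varrho\sqrt{(1-b)\frac kr}\right)+(1-\varrho)\sqrt{1-b}-o_{\mathbb P}(1).
$$
Since $\sqrt{b\varrho}=\varrho\sqrt{1-b}=b/\sqrt{1-b}$, the deterministic part is at least
$$
\frac b{\sqrt{1-b}}\Big(\frac43-\frac1r\Big)+\frac{1-2b}{\sqrt{1-b}}\ \ge\ \kappa-\frac1{\sqrt2\,r}.
$$
This proves part 1.

**Stability.** Let $B$ and $B'$ be the columns selected by the two runs before a group of rows is treated, and put $w=\varepsilon+\#(B\triangle B')/n$. Given the past, and for either perturbation, (1.1) gives
$$
\log\mathbb Ee^{\lambda(Y_i-Y_i')}\le C\lambda^2w\qquad\text{for }|\lambda|\le c\sqrt n .
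$$
It follows that $\mathbb E\max_i|Y_i-Y'_i|\le C(\sqrt{w\ell}+\ell/\sqrt n)$.

Given the scores, the probability that the winner beats all other rows by more than $y$ is
$$
\sum_i\frac{e^{\ell Y_i-y}}{e^{\ell Y_i-y}+\sum_{i'\ne i}e^{\ell Y_{i'}}}\ \ge\ e^{-y}\ \ge\ 1-y .
$$
So the two runs select different rows with probability at most $2\ell\,\mathbb E\max_i|Y_i-Y'_i|$. The same argument applies to columns.

There are $2r+1$ batches of selections. After batch $k$, put
$$
\chi_k=\mathbb E\Big[\frac{\#(A\triangle A')}m+\frac{\#(B\triangle B')}n\Big]+\varepsilon+\frac1{\min(m,n)} .
$$
The bounds above and Jensen's inequality give $\chi_{k+1}\le C\ell^2\sqrt{\chi_k}$. Since $\chi_0\le2\ell^{-C_r}$,
$$
\chi_{2r+1}\le(C\ell^2)^2\,\chi_0^{\,2^{-2r-1}}=O(1/\ell).
$$
Finally, $\varepsilon S\ge\varepsilon\ell\min(m,n)\ge\ell\to\infty$. ∎

### 5.2. Proof of Theorem 4.1

We use the following constants, which depend only on $\gamma$:
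$$
\eta=\frac\gamma8,\qquad \delta=\frac{\eta^2}8,\qquad \Lambda=\frac3\eta+1,\qquad L_0=\Big\lceil\frac{2\Lambda}\delta\Big\rceil+2,\qquad \zeta=\frac\eta{L_0}.
$$
Put $H=\lceil\varepsilon^{-1}\log(1/\delta)\rceil$ and $T=2\lceil\Lambda\rceil H$. Then $T\le C(\gamma)/\varepsilon\le C(\gamma)S$. All terms $o(S)$ below are uniform in $\varepsilon$ and in the procedure.

**Step 1. Reduction to a path.** Let $x^0,x^1,\dots,x^T$ be the stationary Markov chain in which each matrix is the $\varepsilon$-perturbation of the previous one. Let $h_t$ be the value computed from $x^t$. Let $\xi_t$ be the output on $x^t$, always with the same seed. Define
$$
\mathcal P=\{h_t(\xi_t)\ge\kappa+\gamma\text{ for all }t\le T\}\cap\{d(\xi_t,\xi_{t+1})\le\delta\text{ for all }t<T\}.
$$
We shall prove that
$$
\mathbb P(\mathcal P)\le e^{-\delta S/2}. \tag{5.2}
$$

This implies the theorem. Fix the seed, and let $k(x,x^\varepsilon)$ be the indicator of the event in (4.1). The function $k$ is symmetric and the pair $(x,x^\varepsilon)$ is exchangeable. Hence
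$$
\mathcal K\varphi(x)=\mathbb E\big[k(x,x^\varepsilon)\varphi(x^\varepsilon)\mid x\big]
$$
is a self-adjoint contraction on $L^2$. The conditional probability of $\mathcal P$ is $\langle1,\mathcal K^T1\rangle$. Since $T$ is even, the spectral theorem and Jensen's inequality show that it is at least $\langle1,\mathcal K1\rangle^T$. Average over the seed and use Jensen's inequality again. The probability in (4.1) is then at most $\mathbb P(\mathcal P)^{1/T}\le e^{-c\varepsilon S}$.

**Step 2. An almost submodular potential.** Let
$$
\Theta=\{0\}\cup\{1/(k\eta):k\in\mathbb N,\ 1\le k\le2/\eta\}.
$$
A *plan* of order $R$ on a set of lines $U$, at time $t$, colours the lines of $U$ with at most $R$ colours. It assigns a tilt $\theta\in\Theta$ and a time $\tau\le t$ to each pair formed by a row colour and a column colour. Each entry $(i,j)$ of $U$ thus receives a tilt and a time, and it contributes
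$$
\frac{2\theta X^\tau_{ij}}{\sqrt{2mnS}}-\frac{\theta^2}{mn}. \tag{5.3}
$$
The *gain* of the plan is the sum of these contributions. Let $g_{R,t}(U)$ be the largest gain. Put $R_1=L_0$, $R_{k+1}=(R_k+1)^2$ and $\nu=\lceil2(\Lambda+1)/\zeta\rceil$. Define
$$
g_t(U)=\frac1\nu\sum_{k=1}^\nu g_{R_k,t}(U),\qquad \Phi_t(U)=(1+\eta)|U|-g_t(U).
$$
On the scale $S$, the weight $|U|$ is the entropy of the choice of $U$, while $g_t(U)$ measures how unusual its entries have been. The function $\Phi_t$ depends only on $x^0,\dots,x^t$. Since more times become available, $\Phi_{t+1}\le\Phi_t$.

**Lemma 5.1.** *There is an event $\mathcal E_1$, with $\mathbb P(\mathcal E_1^c)\le e^{-S+o(S)}$, on which the following hold for all $t\le T$ and all $U$ with $|U|\le\Lambda$.*

(i) *$\eta|U|-1\le\Phi_t(U)\le(1+\eta)|U|$.*

(ii) *For $V,V'\subset U$,*
$$
\Phi_t(V\cup V')+\Phi_t(V\cap V')\le\Phi_t(V)+\Phi_t(V')+\zeta .
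$$

(iii) *For $V_0\subset\dots\subset V_L=U$ with $L\le L_0$, and for $\theta_1,\dots,\theta_L\in\Theta$,*
$$
\sum_{l=1}^L\Big\{2\theta_l\big(h_t(V_l)-h_t(V_{l-1})\big)-\theta_l^2\big(a(V_l)-a(V_{l-1})\big)\Big\}\le g_t(U)-g_t(V_0)+\zeta .
$$

The proof is in the Appendix.

**Step 3. A memory of the path.** We construct sets $W_t\supset\xi_t$. With each of them we keep a list $Z_1\subset\dots\subset Z_L=W_t$, whose members carry increasing dates. We start with $W_0=\xi_0$ and the list consisting of $W_0$, dated $0$.

To pass from $t$ to $t+1$, let $W_{t+1}$ minimize
$$
\Phi_{t+1}(W)+\zeta\,\#\{l\le L:Z_l\not\subset W\}\qquad\text{over}\quad \xi_{t+1}\subset W\subset W_t\cup\xi_{t+1}. \tag{5.4}
$$
Then update the list in three operations:

- Replace each $Z_l$ by $Z_l\cap W_{t+1}$, keeping its date.
- Append $W_{t+1}$, with date $t+1$.
- As long as some interior member $Z_l$ satisfies $|Z_{l+1}\setminus Z_{l-1}|\le\delta$, delete one such member.

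Ties are broken by a fixed rule. So $W_t$ depends only on the seed and on $x^0,\dots,x^t$. The first member of the list always has date $0$. Put $\phi_t=\Phi_t(W_t)$.

We claim that on $\mathcal P\cap\mathcal E_1$ the following hold at every time $t$.

(a) $\phi_t\le\Phi_t(V)+\eta$ whenever $\xi_t\subset V\subset W_t$.

(b) $|W_t|\le3/\eta$ and $-1\le\phi_t\le2$.

(c) The list has at most $L_0$ members, and $|Z_{l+1}\setminus Z_l|\le\delta$ for all $l$.

(d) A member $Z$ with date $\tau$ satisfies $Z\subset W_\tau$ and $\Phi_t(Z)\le\phi_\tau$.

They hold at $t=0$. Suppose they hold at time $t$. Then $|W_t\cup\xi_{t+1}|\le\Lambda$, so Lemma 5.1 applies to all the sets below.

The penalty in (5.4) lies between $0$ and $\zeta L_0=\eta$, which gives (a). Taking $V=\xi_{t+1}$ in (a) and using (i), we get
$$
\eta|W_{t+1}|-1\le\phi_{t+1}\le1+2\eta\le2 .
$$
This gives (b).

For (c), intersections do not enlarge the gaps between consecutive members. The new gap is contained in $\xi_{t+1}\setminus\xi_t$, so its weight is at most $\delta$. Deletions preserve this bound. When no deletion is possible, any two consecutive gaps have total weight greater than $\delta$. The length of the list is therefore at most $L_0$.

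For (d), write $W=W_{t+1}$ and let $Z$ be a member of the list at time $t$. It suffices to show that
$$
\Phi_{t+1}(Z\cap W)\le\Phi_{t+1}(Z), \tag{5.5}
$$
because $\Phi_{t+1}\le\Phi_t$. This is trivial if $Z\subset W$. Otherwise $W\cup Z$ competes in (5.4), and its penalty is smaller than that of $W$ by at least $\zeta$. Hence $\Phi_{t+1}(W)+\zeta\le\Phi_{t+1}(W\cup Z)$. Together with (ii), this gives (5.5). The penalty thus absorbs the error in (ii), so no error accumulates along the path. The claim is proved.

We also need to know that an old memory is useless in the current matrix.

**Lemma 5.2.** *There is an event $\mathcal E_2$, with $\mathbb P(\mathcal E_2^c)\le e^{-\delta S+o(S)}$, on which the following holds. Suppose that $\tau+H\le t\le T$ and $|W_\tau|\le\Lambda$. Then $h_t(U)\le\eta$ for every $U$ that has at most $m$ rows, has at most $n$ columns, and satisfies $|U\setminus W_\tau|\le\delta$.*

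The proof is in the Appendix. In the remaining steps we work on $\mathcal P\cap\mathcal E_1\cap\mathcal E_2$ and derive a contradiction. This proves (5.2).

**Step 4. A submatrix that can be taken apart.** Start at $t=T$. As long as some $\tau\in(t-H,t)$ has $\phi_\tau>\phi_t+\eta$, replace $t$ by $\tau$. By (b), there are at most $3/\eta$ such moves. Since $T\ge\Lambda H$, we stop at a time $t\ge H$ such that
$$
\phi_\tau\le\phi_t+\eta\qquad\text{for all }\tau\in(t-H,t]. \tag{5.6}
$$
Fix this $t$ and write $\xi=\xi_t$.

Call a member of the list at time $t$ *recent* if its date exceeds $t-H$. The last member is recent and the first is not. Intersect the recent members with $\xi$. After reindexing, we obtain a chain
$$
V_0\subset V_1\subset\dots\subset V_L=\xi,\qquad |V_l\setminus V_{l-1}|\le\delta,\qquad L\le L_0 .
$$
The member just before the first recent one lies in some $W_\tau$ with $\tau\le t-H$. By (c), $|V_0\setminus W_\tau|\le\delta$. Lemma 5.2 then gives
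$$
h_t(V_0)\le\eta. \tag{5.7}
$$

Now write $V_i=Z\cap\xi$, where $Z$ is recent. By (d) and (5.6), $\Phi_t(Z)\le\phi_t+\eta$. By (a), $\Phi_t(Z\cup\xi)\ge\phi_t-\eta$. So (ii) yields
$$
\Phi_t(V_i)\le\Phi_t(\xi)+\Phi_t(Z)-\Phi_t(Z\cup\xi)+\zeta\le\Phi_t(\xi)+3\eta .
$$
With $s_i=|V_i|$, this gives
$$
g_t(\xi)-g_t(V_i)\le1-s_i+4\eta\qquad(0\le i\le L). \tag{5.8}
$$

**Step 5. The value of this submatrix.** If $L=0$, then (5.7) is already a contradiction. So let $L\ge1$. Define
$$
F(s)=\max\{uv:\ u,v\in[0,1],\ bu+(1-b)v=s\}.
$$
Then $F(s)=s^2/(4b(1-b))$ for $s\le2b$, and $F(s)=(s-b)/(1-b)$ for $s\ge2b$. The function $\omega=\sqrt{F'}$ is nondecreasing and bounded by $\sqrt2$, and
$$
\int_0^1\omega(s)\,ds=\frac{\tfrac43b+1-2b}{\sqrt{1-b}}=\kappa .
$$
Since $V_l\subset\xi$, we have $a(V_l)\le F(s_l)$.

For $1\le l\le L$, let $\omega_l$ be the least multiple of $\eta$ that exceeds $\omega(s_l)$, and put $\theta_l=1/\omega_l\in\Theta$. Write
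$$
\Delta h_l=h_t(V_l)-h_t(V_{l-1}),\qquad \Delta a_l=a(V_l)-a(V_{l-1}),\qquad \Gamma_l=2\theta_l\Delta h_l-\theta_l^2\Delta a_l .
$$
Then
$$
2\big(h_t(\xi)-h_t(V_0)\big)=\sum_{l=1}^L\omega_l\Gamma_l+\sum_{l=1}^L\theta_l\Delta a_l . \tag{5.9}
$$

Apply (iii) to the chain $V_i\subset\dots\subset V_L$ and use (5.8). This gives $\sum_{l>i}\Gamma_l\le1-s_i+5\eta$ for every $i$. The $\omega_l$ are nondecreasing and at most $2$. With $\omega_0=0$, summation by parts gives
$$
\sum_l\omega_l\Gamma_l=\sum_{i=0}^{L-1}(\omega_{i+1}-\omega_i)\sum_{l>i}\Gamma_l\le\sum_l\omega_l(s_l-s_{l-1})+10\eta .
$$
The last sum exceeds an upper Riemann sum of $\omega$, of mesh at most $\delta$, by at most $\eta$. Hence
$$
\sum_l\omega_l\Gamma_l\le\kappa+\sqrt2\,\delta+11\eta\le\kappa+12\eta .
$$

The $\theta_l$ are nonincreasing. With $\theta_{L+1}=0$, a second summation by parts gives
$$
\sum_l\theta_l\Delta a_l\le\sum_l(\theta_l-\theta_{l+1})F(s_l)=\theta_1F(s_1)+\sum_{l\ge2}\theta_l\big(F(s_l)-F(s_{l-1})\big)\le\kappa .
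$$
The last inequality holds because $\theta_lF'=\omega^2/\omega_l\le\omega$ on $[0,s_l]$.

By (5.7) and (5.9), we conclude that $h_t(\xi_t)\le\kappa+7\eta<\kappa+\gamma$. This contradicts $\mathcal P$. ∎

### 5.3. Proofs of Corollaries 4.2 and 4.3

Fix the seed, and let $f=\sum_kf_k$ be the orthogonal Hoeffding decomposition of $f$ by degree. In the setting of Remark 1.1, use the Hermite decomposition. Then, by [16, Chapters 8 and 11],
$$
\mathbb E\|f(x)-f(x^\varepsilon)\|^2=2\sum_k\big(1-(1-\varepsilon)^k\big)\,\mathbb E\|f_k\|^2 . \tag{5.10}
$$

*Corollary 4.2, part 1.* Let $\mathcal S$ be the event that a submatrix with the two stated properties exists. Let $\hat\xi$ be the first such submatrix on $\mathcal S$, and an arbitrary one otherwise.

Suppose that $\mathcal S\cap\mathcal S^\varepsilon$ holds and that $\|f(x)-f(x^\varepsilon)\|\le\gamma/25$. Then $d(\hat\xi,\hat\xi^\varepsilon)\le(0.06\gamma)^2/2\le\delta$. By (4.2), (5.10) and Markov's inequality,
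$$
\mathbb P(\mathcal S)^2\le e^{-c\varepsilon S}+1250\,\varepsilon DQ/\gamma^2 .
$$
Both terms tend to $0$ for $\varepsilon=(SDQ)^{-1/2}$.

*Corollary 4.2, part 2.* Take $r\ge1/\gamma$ and $\varepsilon=\ell^{-C_r}$. Let $f$ be the sum of the components of $1_{\hat\xi_r}$ of degree at most $1/\varepsilon$. Then $\mathbb E\|f\|^2\le1$. By (5.10) applied to $1_{\hat\xi_r}$, and by Theorem 3.1,
$$
\mathbb E\|f-1_{\hat\xi_r}\|^2\le\frac{\mathbb E\,d(\hat\xi_r,\hat\xi_r^\varepsilon)}{1-e^{-1}}\to0 .
$$

*Corollary 4.3.* Boppana's theorem [5] states that each output bit has total influence at most $(C\log s)^{k-1}$. The probability that this bit differs between $x$ and $x^\varepsilon$ is at most $\varepsilon$ times its total influence. Hence each index changes with probability $O(\varepsilon D)$, where $D=(C\log s)^{k-1}\log(MN)$.

Let $\mathcal S$ be the event that the output is a submatrix of value at least $\kappa+\gamma$. By Markov's inequality, the last term of (4.2) is $O(\varepsilon D/\delta)$. Take $\varepsilon=(SD)^{-1/2}$. ∎

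## 6. Appendix

### 6.1. Counting sets of lines

For $1\le k\le M$,
$$
\binom Mk\le(eM/k)^k=p^{-k}(em/k)^k\le p^{-k}e^m ,
$$
and similarly for columns. Moreover, $m+n=o(S)$. So the number of sets $U$ with prescribed numbers of rows and columns is at most $e^{S|U|+o(S)}$.

If $|U|\le\Lambda$, then $U$ contains $O(m+n)=o(S)$ lines and has bounded area, because $b\ge b_0$. In particular, for fixed $s\le\Lambda$,
$$
\#\{U:|U|\le s\}\le e^{sS+o(S)}. \tag{6.1}
$$

### 6.2. Proof of Lemma 5.1

Let $R=R_{\nu+1}$, which is a constant. Fix a set $U$ with $|U|\le\Lambda$, and fix a plan of order $R$ on $U$ at time $T$.

The plan uses each entry at one time only, and the trajectories of different entries are independent. So the contributions (5.3) are independent. By (5.1), the expectation of $\exp(S\cdot\text{gain})$ is $e^{o(S)}$. The gain therefore exceeds $|U|+1$ with probability at most $e^{-S(|U|+1)+o(S)}$.

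The number of plans on $U$ is at most
$$
R^{o(S)}\big(\#\Theta\,(T+1)\big)^{R^2}=e^{o(S)} .
$$
Take a union bound over the plans and over $U$, using Section 6.1. We obtain an event $\mathcal E_1$ of the required probability on which
$$
g_{R,T}(U)\le|U|+1\qquad\text{whenever }|U|\le\Lambda .
$$
The function $g_{R,t}$ is nonnegative, and it is nondecreasing in $R$ and in $t$. This proves (i). By telescoping, it also gives
$$
\frac1\nu\sum_{k=1}^\nu g_{R_{k+1},t}(U)\le g_t(U)+\frac{\Lambda+1}\nu\le g_t(U)+\frac\zeta2 . \tag{6.2}
$$

For (ii), take optimal plans of order $R_k$ on $V$ and on $V'$. Colour each line of $V\cup V'$ by its pair of colours, using an extra symbol when the line is missing from one of the two sets. This needs at most $R_{k+1}$ colours. Define a plan on $V\cup V'$ as follows:

- on the entries of $V$, use the plan of $V$;
- on the remaining entries of $V'$, use the plan of $V'$;
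- on all other entries, use the tilt $0$.

On $V\cap V'$, use the restriction of the plan of $V'$. The entries common to $V$ and $V'$ are exactly the entries of $V\cap V'$. So the two new gains have the same sum as the two original gains, and
$$
g_{R_{k+1},t}(V\cup V')+g_{R_{k+1},t}(V\cap V')\ge g_{R_k,t}(V)+g_{R_k,t}(V').
$$
Average over $k$ and apply (6.2) twice. Since the weight is additive, (ii) follows.

For (iii), take an optimal plan of order $R_k$ on $V_0$, and give one new colour to each layer $V_l\setminus V_{l-1}$. This uses at most $R_k+L_0\le R_{k+1}$ colours. On the entries of $V_l$ that are not entries of $V_{l-1}$, use the tilt $\theta_l$ and the time $t$. The gain of this plan is $g_{R_k,t}(V_0)$ plus the sum in (iii). Average over $k$ and apply (6.2). ∎

### 6.3. Proof of Lemma 5.2

Fix $\tau$ and $t\ge\tau+H$, and put $\rho=(1-\varepsilon)^{t-\tau}\le\delta$. We can write
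$$
X^t_{ij}=\iota_{ij}X^\tau_{ij}+(1-\iota_{ij})\tilde X_{ij}.
$$
Here the $\iota_{ij}$ are i.i.d. Bernoulli variables with mean $\rho$, and $\tilde X$ is a copy of $X$. They are independent of each other, of the seed, and of the path up to time $\tau$. In the setting of Remark 1.1, the two terms are $\rho X^\tau_{ij}$ and $\sqrt{1-\rho^2}\,\tilde X_{ij}$. Split $h_t=h'+h''$ accordingly. Every set $U$ considered below has $a(U)\le1$ and $|U|\le1$.

In the range of (5.1), the first term has log moment generating function at most $(1+o(1))\delta\lambda^2/2$. For a fixed $U$, Chernoff's bound gives
$$
\mathbb P\big(h'(U)>\sqrt{2\delta}\big)\le e^{-2S+o(S)} .
$$
By (6.1), the inequality $h'(U)\le\sqrt{2\delta}$ holds for all such $U$ outside an event of probability $e^{-S+o(S)}$.

For the second term, condition on the seed and on the path up to time $\tau$. This fixes $W_\tau$. For a fixed $U$, Chernoff's bound gives
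$$
\mathbb P\big(h''(U)>\sqrt{2\delta}\big)\le e^{-2\delta S+o(S)} .
$$
If $|W_\tau|\le\Lambda$, then $W_\tau$ has $e^{o(S)}$ subsets. By (6.1), there are then at most $e^{\delta S+o(S)}$ sets $U$ with $|U\setminus W_\tau|\le\delta$. So $h''(U)\le\sqrt{2\delta}$ holds for all of them outside an event of probability $e^{-\delta S+o(S)}$.

Finally, $2\sqrt{2\delta}=\eta$, and there are $e^{o(S)}$ pairs $(\tau,t)$. ∎

## References

[1] Addario-Berry, L. and Maillard, P. (2019). The algorithmic hardness threshold for continuous random energy models. *Math. Stat. Learn.* **2**, 77–101.

[2] Bhamidi, S., Dey, P.S. and Nobel, A.B. (2017). Energy landscape for large average submatrix detection problems in Gaussian random matrices. *Probab. Theory Related Fields* **168**, 919–983.

[3] Bhamidi, S., Gamarnik, D. and Gong, S. (2025). Finding a dense submatrix of a random matrix. Sharp bounds for online algorithms. Preprint.

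[4] Bienstock, D. and Seymour, P. (1991). Monotonicity in graph searching. *J. Algorithms* **12**, 239–245.

[5] Boppana, R.B. (1997). The average sensitivity of bounded-depth circuits. *Inform. Process. Lett.* **63**, 257–261.

[6] Butucea, C. and Gayraud, G. (2013). Sharp detection of smooth signals in a high-dimensional sparse matrix with indirect observations. arXiv preprint.

[7] Butucea, C. and Ingster, Yu.I. (2013). Detection of a sparse submatrix of a high-dimensional noisy matrix. *Bernoulli* **19**, 2652–2688.

[8] Dembo, A. and Zeitouni, O. (1998). *Large Deviations Techniques and Applications*, 2nd ed. Springer, New York.

[9] Gamarnik, D., Jagannath, A. and Wein, A.S. (2024). Hardness of random optimization problems for Boolean circuits, low-degree polynomials, and Langevin dynamics. *SIAM J. Comput.* **53**, 1–46.

[10] Gamarnik, D. and Li, Q. (2018). Finding a large submatrix of a Gaussian random matrix. *Ann. Statist.* **46**, 2511–2561.

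[11] Huang, B. and Sellke, M. (2025). Tight Lipschitz hardness for optimizing mean field spin glasses. *Comm. Pure Appl. Math.* **78**, 60–119.

[12] Huang, B. and Sellke, M. (2025). Strong low degree hardness for stable local optima in spin glasses. Preprint.

[13] Knight, P. and Chhor, J. (2026). Minimax optimal submatrix detection: Sharp non-asymptotic rates. arXiv:2605.09569.

[14] Kunisky, D. (2025). Low coordinate degree algorithms I: Universality of computational thresholds for hypothesis testing. *Ann. Statist.* **53**.

[15] Ma, Z. and Wu, Y. (2015). Computational barriers in minimax submatrix detection. *Ann. Statist.* **43**, 1089–1116.

[16] O'Donnell, R. (2014). *Analysis of Boolean Functions*. Cambridge University Press.

[17] Shabalin, A.A., Weigman, V.J., Perou, C.M. and Nobel, A.B. (2009). Finding large average submatrices in high dimensional data. *Ann. Appl. Stat.* **3**, 985–1012.

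[18] Sun, X. and Nobel, A.B. (2013). On the maximal size of large-average and ANOVA-fit submatrices in a Gaussian random matrix. *Bernoulli* **19**, 275–294.

[19] Wein, A.S. (2021). Optimal low-degree hardness of maximum independent set. *Math. Stat. Learn.* **4**, 221–251.
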